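# Universality of skinning maps: critical points and arbitrarily large fibres for every boundary surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaster constructed non-injective skinning maps with critical points for certain 3-manifolds with rank-one cusps. We determine all rescaled limits of skinning maps with a fixed boundary surface: they are exactly the holomorphic gradient maps on the Bers slice. It follows that for every boundary surface, in particular every closed surface of genus at least two, there are skinning maps with critical points and with arbitrarily large fibres. These points can be placed in prescribed open subsets of Teichmüller space.

## 1. Introduction

Let $S$ be a connected oriented surface of genus $g$ with $n$ punctures, where $3g-3+n\ge1$. Let $\mathcal M(S)$ be the class of oriented acylindrical pared 3-manifolds $M=(M_0,P)$ with an identification of $\partial M_0\setminus P$ with $S$. Each annulus of $P$ gives two punctures, so we assume that $n$ is even. If $n=0$ we require $P=\emptyset$. In that case $\mathcal M(S)$ consists of the compact hyperbolic 3-manifolds with totally geodesic boundary $S$.

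For $X\in\mathcal T(S)$, the geometrically finite structure on $M$ with conformal boundary $X$ has a quasi-Fuchsian boundary subgroup $QF(X,\sigma_M(X))$. This defines Thurston's holomorphic *skinning map* $\sigma_M:\mathcal T(S)\to\mathcal T(\bar S)$.

### Previous results

Gaster [G] found a pared genus-two handlebody, bounded by a four-punctured sphere, whose skinning map is not injective and has a critical point. Its finite covers give examples whose boundary has even genus and four or six punctures.

Dumas [D] proved that skinning maps of manifolds without rank-one cusps are open and finite-to-one. His proof gives no bound on the fibres. He raises the question whether these maps are always immersions, and notes that Gaster's negative answer is in the setting of rank-one cusps. Luo and Zhang [LZ] also cite Gaster's examples and remark that the existence of critical points is not known in general.

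I know of no earlier example of a critical point or of non-injectivity with closed boundary. I also know of no earlier result showing that fibres can be arbitrarily large for a fixed surface.

### New results

Fix $Y\in\mathcal T(\bar S)$. Let $Q$ be the space of integrable holomorphic quadratic differentials on $Y$, so that $Q^*=T_Y\mathcal T(\bar S)$. Let $\beta:\mathcal T(S)\to Q$ be the Bers embedding, with image $\mathcal B$. Fix a holomorphic embedding $\kappa:\mathcal T(\bar S)\to Q^*$ with $\kappa(Y)=0$ and $d\kappa_Y=\mathrm{id}$.

Call $v:\mathcal T(S)\to Q^*$ a *blow-up* if there are $M_j\in\mathcal M(S)$ and positive numbers $t_j\to0$ such that
$$t_j^{-1}\,\kappa\circ\sigma_{M_j}\longrightarrow v\quad\text{locally uniformly.}$$
The set of blow-ups is closed under locally uniform limits. For a holomorphic function $F$ on $\mathcal B$, write $\nabla F:\mathcal B\to Q^*$ for its differential.

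**Theorem A.** *A map $v$ is a blow-up if and only if $v=\nabla F\circ\beta$ for some holomorphic function $F$ on $\mathcal B$.*

For the four-punctured sphere, this says that every holomorphic function on Teichmüller space is a blow-up.

**Theorem B.** *Let $Y\in\mathcal T(\bar S)$, and let $O_1,\dots,O_N$ be disjoint nonempty open subsets of $\mathcal T(S)$. Let $r_1,\dots,r_N$ be positive integers with $r_i(r_i+1)/2\le 3g-3+n$. Then there is $M\in\mathcal M(S)$ such that each $O_i$ contains*

1. *a point of $\sigma_M^{-1}(Y)$ at which $d\sigma_M$ is invertible, and*
2. *a point at which $\ker d\sigma_M$ has dimension exactly $r_i$.*

Taking all $r_i=1$ gives the following.

**Corollary C.** *For every $g\ge2$ and every $N$, there is a compact hyperbolic 3-manifold with connected totally geodesic boundary of genus $g$ whose skinning map has critical points and a fibre with at least $N$ points. For the four-punctured sphere, there is a skinning map with at least $N$ critical points and a fibre with at least $N$ points.*

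The "only if" half of Theorem A is a form of the known Lagrangian property of skinning maps (see the introduction of [D]). The "if" half and its consequences are new. Unlike Gaster's examples, our manifolds are not explicit, and when $n>0$ their paring loci may include tori.

### Method and tools

We attach small 1-handles to the bottom of a quasi-Fuchsian manifold and hold the new bottom conformal structure fixed (§3). A cluster of handles of size $\varepsilon$ with $k$-fold symmetry first affects the resulting skinning map at order $\varepsilon^k$. A residue calculation shows that these leading terms span the gradients of all monomials of degree at least two (§4). We then approximate these maps by skinning maps of manifolds in $\mathcal M(S)$ (§5).

Gaster also uses symmetry to constrain a skinning map. The residue calculation is modelled on the operator product expansion of the stress tensor in conformal field theory. Section 5 adapts the circle reflections of Thurston and Brooks [B] and Kent's idea of capping off boundary components [K].

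We freely use the Ahlfors–Bers theory, the $\lambda$-lemma, the Klein–Maskit combination theorems, Poincaré's polyhedron theorem [Ma], and Ahlfors' theorem that a geometrically finite limit set other than the sphere has area zero. Recall that normalized quasiconformal maps converge uniformly if their Beltrami coefficients converge in spherical measure and have norms bounded away from $1$. We also use the following results.

* **(F1)** (Shiga [S]; see also [DD].) The domain $\mathcal B$ is polynomially convex. By the Oka–Weil theorem, polynomials are therefore dense in the holomorphic functions on $\mathcal B$.
* **(F2)** (Kent [K], refining Fujii–Soma [FS].) Let $\Sigma$ be closed of genus at least two, and let $L>0$. The totally geodesic boundaries of those $W\in\mathcal M(\Sigma)$ that have a boundary collar of depth $L$ are dense in $\mathcal T(\Sigma)$.
* **(F3)** (Kent–Minsky [KM, Theorem 1].) For such $W$, if $L\ge L_0$ then the image of $\sigma_W$ has diameter less than $Ce^{-L}$. Here $C$ and $L_0$ depend only on the genus and on a lower bound for the injectivity radius of $\partial W$.
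* **(F4)** (Thurston's Bounded Image Theorem; see [K], [BBCM].) The skinning map of an acylindrical pared manifold has bounded image.

## 2. Reciprocity

Write $\mathcal Sf$ for the Schwarzian derivative. Pair quadratic and Beltrami differentials by $\langle\varphi,\eta\rangle=\iint\varphi\eta\,dA$. For a bounded Beltrami differential $\nu$ on the sphere, put
$$T\nu(z)=-\frac6\pi\iint\frac{\nu(z')}{(z'-z)^4}\,dA(z')$$
on any open set where $\nu$ vanishes. If $F_t$ is conformal on that set and has Beltrami coefficient $t\nu+O(t^2)$, then $\mathcal SF_t=t\,T\nu+O(t^2)$ there.

The next lemma is a version of McMullen's Kleinian reciprocity [Mc2].

**Lemma 2.1.** *Let $G$ be a torsion-free Kleinian group with $\infty$ in its limit set. Let $U$ be a simply connected component of $\Omega(G)$ with stabilizer $\Gamma$, such that $U/\Gamma$ has finite area. Put $\Omega'=\Omega(G)\setminus GU$. Let $\eta,\eta',\nu$ be bounded $G$-invariant Beltrami differentials, with $\eta,\eta'$ vanishing off $GU$ and $\nu$ vanishing off $\Omega'$. Then:*

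(a) $\displaystyle\iint_{U/\Gamma}\eta\,T\nu=\iint_{\Omega'/G}\nu\,T\eta$.

(b) *The integral $\displaystyle\iint_{U/\Gamma}\eta'\,T(\eta\,1_{\mathbb C\setminus U})$ is symmetric in $\eta$ and $\eta'$.*

*Proof.* The measure $\eta(z)\nu(z')(z-z')^{-4}dA(z)dA(z')$ is invariant under the diagonal action of $G$. Both sides of (a) are $-6/\pi$ times its integral over $(GU\times\Omega')/G$.

The expression in (b) is the analogous integral over pairs of points in different components of $GU$, modulo $G$. This set is symmetric in the two points.

Fubini's theorem applies in both cases. Indeed,
$$\iint_{\mathbb C\setminus U}|z-z'|^{-4}dA(z')\le\pi\operatorname{dist}(z,\partial U)^{-2},$$
and by Koebe's theorem the right side is at most a constant times the hyperbolic area density of $U$. ∎

Let $\mathrm{Pr}(X,Y')$ be the projective structure that $QF(X,Y')$ induces on $X$. Differences of these structures lie in $T_X^*\mathcal T(S)$ and depend holomorphically on all variables. Define a holomorphic pairing
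$$K_{X,Y'}(\eta,u)=\langle\partial_{Y'}\mathrm{Pr}(X,Y')u,\ \eta\rangle,\qquad \eta\in T_X\mathcal T(S),\quad u\in T_{Y'}\mathcal T(\bar S).$$
If we represent $\eta$ and $u$ by Beltrami differentials on the top and bottom of $QF(X,Y')$, this equals $\iint_X\eta\,Tu$. Lemma 2.1(a) gives
$$K_{X,Y}(\eta,u)=\langle d\beta_X(\eta),u\rangle. \tag{2.1}$$
Since $Y$ was arbitrary, $K$ is everywhere nondegenerate.

**Lemma 2.2.** *For $M\in\mathcal M(S)$, the holomorphic field of bilinear forms*
$$b^M_X(\eta,\eta')=K_{X,\sigma_M(X)}(\eta',d\sigma_M(\eta))$$
*is symmetric and has kernel $\ker d\sigma_M$.*

*Proof.* Let $G$ uniformize $M$ with conformal boundary $X=U/\Gamma$, and extend $\eta$ $G$-invariantly. Then $d\sigma_M(\eta)$ is represented by $\eta\,1_{\mathbb C\setminus U}$, so symmetry is Lemma 2.1(b). The statement about kernels holds because $K$ is nondegenerate. ∎

If $t_j^{-1}\kappa\circ\sigma_{M_j}\to v$, then $\sigma_{M_j}\to Y$, and (2.1) gives
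$$t_j^{-1}b^{M_j}(\eta,\eta')\longrightarrow\langle d\beta(\eta'),dv(\eta)\rangle \tag{2.2}$$
locally uniformly. So $v\circ\beta^{-1}:\mathcal B\to Q^*$ has symmetric derivative. As $\mathcal B$ is simply connected, this map is a gradient. **This proves the "only if" half of Theorem A.**

For the converse it is convenient to use holomorphic 1-forms on $\mathcal T(S)$. Given holomorphic maps $\sigma:\mathcal T(S)\to\mathcal T(\bar S)$ and $v:\mathcal T(S)\to Q^*$, put
$$\omega_\sigma(X)=\mathrm{Pr}(X,\sigma(X))-\mathrm{Pr}(X,Y),\qquad \theta_v(\eta)=\langle d\beta_X(\eta),v(X)\rangle.$$
The map $v\mapsto\theta_v$ is a linear homeomorphism for locally uniform convergence, and it takes $\nabla F\circ\beta$ to $d(F\circ\beta)$. By (2.1) and Taylor's theorem,
$$\omega_\sigma=\theta_{\kappa\circ\sigma}+O(|\kappa\circ\sigma|^2) \tag{2.3}$$
on compact sets, as $\sigma\to Y$.

## 3. Attaching handles

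Fix $X_0\in\mathcal T(S)$ and let $\Gamma=QF(X_0,Y)$. Call its components $U$ and $V$, with $U/\Gamma=X_0$ and $V/\Gamma=Y$. Normalize so that $0\in V$ and $\infty\in\partial U$. Solutions of the Beltrami equation are normalized to fix $\infty$ and two other chosen points of $\partial U$. Let $\Delta$ be an open round disc about $0$ whose closure embeds in $Y$.

A *handle* is a triple $h=(p,q,\tau)\in\mathbb C^3$. Its *feet* are the closed discs of radius $|\tau|^{1/2}$ about $p$ and $q$. If $\tau\ne0$, the Möbius map
$$\gamma_h(z)=q+\frac{\tau}{z-p}$$
takes the exterior of the first foot to the interior of the second. A finite system $\mathbf h$ of handles is *admissible* if all its feet are disjoint and lie in $\Delta$. This is an open condition, and it allows $\tau=0$.

For admissible $\mathbf h$, let $G=G(\mathbf h)$ be generated by $\Gamma$ and the maps $\gamma_h$ with $\tau\ne0$. The combination theorems give the following facts.

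* The group $G$ is a geometrically finite free product of $\Gamma$ and a free group. All its parabolics are conjugate into $\Gamma$.
* The domain $U$ is a component of $\Omega(G)$ with stabilizer $\Gamma$. Every other $G$-translate of $U$ lies in a $\Gamma$-translate of a foot.
* The set $\Omega'=\Omega(G)\setminus GU$ covers the surface $Z$ obtained from $Y$ by removing the interiors of the feet and pairing their boundary circles.

Represent $X\in\mathcal T(S)$ by a continuous $\Gamma$-invariant Beltrami coefficient $\mu$ on $U$. Let $\mu^G$ be its $G$-invariant extension, equal to zero off $GU$. Let $f_{\mathbf h}$ be the normalized solution for $\mu^G$. By standard deformation theory, its restriction to the complement of $GU$ depends only on $X$, and does so holomorphically. Put
$$\sigma_{\mathbf h}(X)=f_{\mathbf h}(V)/f_{\mathbf h}\Gamma f_{\mathbf h}^{-1},\qquad \omega_{\mathbf h}=\omega_{\sigma_{\mathbf h}},\qquad \varphi_{\mathbf h}=\mathcal Sf_{\mathbf h}\ \text{ on }\Omega'.$$
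Since $f_{\mathbf h}$ conjugates $G$ to a Möbius group, $\varphi_{\mathbf h}$ is a $G$-invariant quadratic differential. We suppress its dependence on $X$, and $d$ denotes differentiation in $X$. For the empty system,
$$\sigma_\emptyset\equiv Y,\qquad \varphi_\emptyset=\beta(X)-\beta(X_0), \tag{3.1}$$
where the last differential is lifted to $V$.

**Lemma 3.1.**

(a) *Let admissible systems $\mathbf h^j$ converge to a system $\mathbf h$. Suppose the handles of $\mathbf h$ with $\tau\neq0$ form an admissible system $\mathbf h'$. Suppose also that the other feet of $\mathbf h$ are points of $\Delta$, not necessarily distinct, outside the feet of $\mathbf h'$. Then, for each $X$, we have $f_{\mathbf h^j}\to f_{\mathbf h'}$ and $\sigma_{\mathbf h^j}(X)\to\sigma_{\mathbf h'}(X)$.*

(b) *The map $\sigma_{\mathbf h}(X)$ is jointly holomorphic in $X$ and the admissible system $\mathbf h$. The functions $f_{\mathbf h}(z)$ and $\varphi_{\mathbf h}(z)$ are jointly holomorphic in $(X,\mathbf h,z)$ for $z\in\Delta$ outside the feet.*

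*Proof.* (a) The limit set of $G(\mathbf h')$ has area zero. So almost every $z$ has the form $\gamma(z')$, where $\gamma\in G(\mathbf h')$ and $z'$ lies either in $U$, or in $V$ outside the $\Gamma$-translates of the feet of $\mathbf h$. Let $\gamma_j\in G(\mathbf h^j)$ be given by the same word as $\gamma$. Then $\gamma_j^{-1}z\to z'$.

In the first case, $\mu^{G(\mathbf h^j)}(z)\to\mu^{G(\mathbf h')}(z)$ by continuity of $\mu$. In the second case, both values are zero for large $j$. Hence the normalized solutions converge, and so do the marked quasi-Fuchsian groups they define.

(b) First fix $\mu$ and a system $\mathbf h^0$ with all $\tau^0\ne0$. For each foot $e$, choose a smooth cutoff $\chi_e$ equal to $1$ near $e$. Take their supports to be disjoint and as close to the feet as we like. For $\mathbf h$ near $\mathbf h^0$, define a diffeomorphism of $\Delta$ by
$$w_{\mathbf h}(z)=z+\sum_e\chi_e(z)\,(A_e(z)-z), \tag{3.2}$$
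where $A_e(z)=z-p^0+p$ at a first foot and $A_e(z)=q+(\tau/\tau^0)(z-q^0)$ at a second foot. Extend it $\Gamma$-equivariantly, and by the identity off $\Gamma\Delta$.

On the boundary of a first foot we have $w_{\mathbf h}\circ\gamma_{h^0}=\gamma_h\circ w_{\mathbf h}$. The images of the feet are disjoint round discs paired by the maps $\gamma_h$. Thus the restriction of $w_{\mathbf h}$ to a fundamental domain extends to an equivariant holomorphic motion of $\Omega(G(\mathbf h^0))$. By the $\lambda$-lemma it extends to quasiconformal maps of the sphere, which we again call $w_{\mathbf h}$. These conjugate $G(\mathbf h^0)$ to $G(\mathbf h)$ and are the identity on $\overline U$. Their Beltrami coefficients $\nu_{\mathbf h}$ vanish off $\Omega'$ and are holomorphic in $\mathbf h$.

The Beltrami coefficient of $f_{\mathbf h}\circ w_{\mathbf h}$ is $\mu^{G(\mathbf h^0)}+\nu_{\mathbf h}$. So this composition is holomorphic in $\mathbf h$. It equals $f_{\mathbf h}$ on $\overline U$, and on $\Delta$ outside the supports of the cutoffs. This proves holomorphy in $\mathbf h$ where all $\tau\ne0$.

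Part (a) and Riemann's extension theorem give holomorphy across the hyperplanes $\tau=0$. Hartogs' theorem gives joint holomorphy. ∎

For a handle $h=(p,q,\tau)$ of $\mathbf h$, define a function of $X$ by
$$a_h=\frac1{2\pi i}\oint(z-q)\,\varphi_{\mathbf h}(z)\,dz,$$
where the contour surrounds the foot at $q$ and no other foot.

**Lemma 3.2.** $\ \tau\,\partial_\tau\omega_{\mathbf h}=-\pi\,da_h$.

*Proof.* By continuity we may assume that all the parameters $\tau$ are nonzero. Let $\mathbf h(t)$ be obtained by replacing the parameter $\tau$ of $h$ by $e^t\tau$. By (3.2), $w_{\mathbf h(t)}$ has Beltrami coefficient $t\nu+O(t^2)$. Here $\nu$ is the $G$-invariant extension of $(z-q)\chi_{\bar z}$, and $\chi$ is the cutoff at $q$.

Write $f=f_{\mathbf h}$. The map $F_t=f_{\mathbf h(t)}\circ w_{\mathbf h(t)}\circ f^{-1}$ has Beltrami coefficient $tf_*\nu+O(t^2)$. It is conformal on $f(U)$, and its Schwarzian there is $\omega_{\mathbf h(t)}(X)-\omega_{\mathbf h}(X)$. Hence $\tau\partial_\tau\omega_{\mathbf h}(X)=T(f_*\nu)$ on $f(U)$.

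Represent $\eta\in T_X\mathcal T(S)$ by an $fGf^{-1}$-invariant Beltrami differential on $f(GU)$. The chain rule for Schwarzians gives $d\varphi_{\mathbf h}(\eta)=f^*(T\eta)$ on $\Omega'$. Lemma 2.1(a) and Stokes' theorem now give
$$\langle\tau\partial_\tau\omega_{\mathbf h},\eta\rangle=\iint(z-q)\chi_{\bar z}\;d\varphi_{\mathbf h}(\eta)\,dA=-\frac1{2i}\oint(z-q)\,d\varphi_{\mathbf h}(\eta)\,dz=-\pi\,da_h(\eta).\qquad∎$$

Below, $[\tau^l]$ denotes the coefficient of $\tau^l$ in a Taylor series.

**Lemma 3.3.** *Let $\mathbf h(\tau)$, for $\tau$ near $0$, be a holomorphic family of admissible systems containing the handle $h=(p,q,\tau)$, with $p,q$ fixed. The other handles may also vary with $\tau$. Then*
$$a_h=\frac{\tau^2}{3}\,\varphi_{\mathbf h(0)}(p)\,\varphi_{\mathbf h(0)}(q)+O(\tau^3).$$

*Proof.* Abbreviate $f_{\mathbf h(\tau)}$ and $\varphi_{\mathbf h(\tau)}$ to $f_\tau$ and $\varphi_\tau$. Note that $f_0$ is conformal near $p$ and $q$. On annuli around the two feet, write
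$$\varphi_\tau(p+z)=\sum_{l\in\mathbb Z}A_l(\tau)z^{l-2},\qquad \varphi_\tau(q+z)=\sum_{l\in\mathbb Z}B_l(\tau)z^{l-2}.$$
The coefficients are holomorphic at $\tau=0$ by Lemma 3.1, and $a_h=B_0$. Invariance under $\gamma_h$ gives $B_{-l}=\tau^lA_l$. Since $A_1(0)=0$ and $A_2(0)=\varphi_0(p)$, we obtain
$$B_{-1}=O(\tau^2),\qquad B_{-2}=\tau^2\varphi_0(p)+O(\tau^3),\qquad B_{-l}=O(\tau^3)\quad(l\ge3). \tag{3.3}$$

Near $q$, expand $f_\tau=f_0+\tau u_1+\tau^2u_2+\cdots$. The functions $u_i$ are single-valued and holomorphic on a punctured disc about $q$. The linearization $\mathcal D$ of the Schwarzian at $f_0$ has the two expressions
$$\mathcal Du=(f_0')^2\,\big((u\circ f_0^{-1})'''\circ f_0\big)=\xi'''+2\varphi_0\xi'+\varphi_0'\xi,\qquad \xi=u/f_0'.$$
Apply the first expression to the Laurent series of $u\circ f_0^{-1}$. It shows that if $\mathcal Du$ has a pole of order at most $3$ at $q$, then $u$ is holomorphic at $q$. If the order is at most $4$, then $u$ has at most a simple pole.

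By (3.3), $\mathcal Du_1=[\tau^1]\varphi_\tau$ has a pole of order at most $2$. So $u_1$ is holomorphic at $q$, and $B_0=O(\tau^2)$. Next,
$$[\tau^2]\varphi_\tau=\mathcal Du_2+[\tau^2]\,\mathcal S(f_0+\tau u_1),$$
and the last term is holomorphic at $q$. By (3.3) again,
$$\mathcal Du_2=\varphi_0(p)(z-q)^{-4}+O\big((z-q)^{-3}\big).$$
Thus $u_2/f_0'$ is $c/(z-q)$ plus a holomorphic function, where $-6c=\varphi_0(p)$. By the second expression for $\mathcal D$, the coefficient of $(z-q)^{-2}$ in $\mathcal Du_2$ is $-2c\,\varphi_0(q)=\varphi_0(p)\varphi_0(q)/3$. This coefficient is $[\tau^2]B_0$. ∎

## 4. Symmetric clusters of handles

For $c,\lambda\in\mathbb C$, put $c+\lambda(p,q,\tau)=(c+\lambda p,\ c+\lambda q,\ \lambda^2\tau)$. A *$k$-rosette* is a finite system of handles that has all $\tau\ne0$, has disjoint feet in $\mathbb C$, and is permuted by multiplication by $\zeta=e^{2\pi i/k}$.

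Let $\mathbf h$ be a $k$-rosette and let $c\in\Delta$. For small $\varepsilon\ne0$, the system $c+\varepsilon\mathbf h$ is admissible. By Lemma 3.1, $\kappa\circ\sigma_{c+\varepsilon\mathbf h}$ extends holomorphically to $\varepsilon=0$, with value $0$. Replacing $\varepsilon$ by $\zeta\varepsilon$ does not change the group. Therefore
$$\kappa\circ\sigma_{c+\varepsilon\mathbf h}=\varepsilon^kv_{\mathbf h,c}+O(\varepsilon^{2k}),$$
where $v_{\mathbf h,c}(X)$ is holomorphic in $(c,X)$. By (2.3),
$$\theta_{v_{\mathbf h,0}}=[\varepsilon^k]\,\omega_{\varepsilon\mathbf h}. \tag{4.1}$$
Let $\mathcal L$ be the closed complex linear span of the maps $v_{\mathbf h,0}$, over all $k$ and all $k$-rosettes.

**Proposition 4.1.** *Every element of $\mathcal L$ is a locally uniform limit of maps $t_j^{-1}\kappa\circ\sigma_{\mathbf h^j}$, where the systems $\mathbf h^j$ are admissible and $t_j\downarrow0$.*

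*Proof.* It suffices to treat a finite sum $\sum\alpha_iv_{\mathbf h_i,0}$, where $\mathbf h_i$ is a $k_i$-rosette. By continuity in $c$, it suffices to treat $\sum\alpha_iv_{\mathbf h_i,c_i}$ for distinct points $c_i$ near $0$.

Let $\mathbf h$ be the union of the systems $c_i+\varepsilon_i\mathbf h_i$. By Lemma 3.1, $\kappa\circ\sigma_{\mathbf h}$ extends holomorphically to a polydisc in the variables $\varepsilon_i$, and setting $\varepsilon_i=0$ deletes the $i$-th rosette. The symmetries act on the variables separately. So the extension is a holomorphic function of the variables $s_i=\varepsilon_i^{k_i}$. Restricting to the coordinate axes identifies its linear part:
$$\kappa\circ\sigma_{\mathbf h}=\sum_is_iv_{\mathbf h_i,c_i}+O(|s|^2),$$
locally uniformly in $X$. Now take $s_i=t\alpha_i$ and let $t\downarrow0$. ∎

**Proposition 4.2.** *If $F$ is a polynomial on $Q$ with $\nabla F(\beta(X_0))=0$, then $\nabla F\circ\beta\in\mathcal L$.*

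*Proof.* Write $\varphi_\emptyset(z)=\sum_{l\ge2}\ell_l(X)z^{l-2}$. By (3.1), each $\ell_l$ is a linear functional of $\beta(X)-\beta(X_0)$. These functionals span $Q^*$, because a quadratic differential is determined by its Taylor series at a point. It therefore suffices to prove that
$$d(\ell_{l_0}\ell_{l_1}\cdots\ell_{l_m})\in\theta(\mathcal L)\qquad\text{for all }m\ge1\text{ and all }l_i\ge2, \tag{4.2}$$
where $\theta(\mathcal L)=\{\theta_v:v\in\mathcal L\}$. Put $k=l_0+\dots+l_m$.

*A family of rosettes.* Choose $x_0,\dots,x_m\in\mathbb C^*$ with distinct $k$-th powers. Choose $\delta>0$ so that the discs of radius $2\delta$ about the points $\zeta^jx_i$ are disjoint. For $1\le i\le m$, consider handles $h_i=(p_i,x_i,\tau_i)$ with
$$p_1=x_0,\qquad |p_i-x_{i-1}|=\delta\quad(i\ge2),\qquad |\tau_i|\le\delta^2/9.$$
For $0\le r\le m$, let $\mathbf h_r=\{\zeta^jh_i: i\le r,\ j\in\mathbb Z/k\}$. Its feet are disjoint. When all $\tau_i\ne0$, the system $\mathbf h_m$ is a $k$-rosette. For small $\varepsilon\ne0$, all the systems $\varepsilon\mathbf h_r$ are admissible.

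Put $\lambda_j=\varepsilon\zeta^j$ and
$$\varphi_{r,j}(z)=\lambda_j^2\,\varphi_{\varepsilon\mathbf h_r}(\lambda_jz).$$
Setting $\tau_r=0$ turns $\varphi_{r,j}$ into $\varphi_{r-1,j}$. Apply Lemma 3.3 to the handle $\lambda_jh_r$ of $\varepsilon\mathbf h_r$. After a change of variable, it gives
$$a_{\lambda_jh_r}=\frac1{2\pi i}\oint_{|z-x_r|=\delta}(z-x_r)\varphi_{r,j}(z)\,dz=\frac{\tau_r^2}3\,\varphi_{r-1,j}(p_r)\,\varphi_{r-1,j}(x_r)+O(\tau_r^3). \tag{4.3}$$

*Removing the handles one at a time.* For $0\le r\le m-1$, define
$$\Phi_r=\sum_{j\in\mathbb Z/k}\varphi_{r,j}(p_{r+1})\prod_{i=r+1}^m\varphi_{r,j}(x_i).$$
By Lemma 3.2 and the chain rule, $\tau_m\partial_{\tau_m}\omega_{\varepsilon\mathbf h_m}=-\pi\sum_j da_{\lambda_jh_m}$. Together with (4.3), this gives
$$[\tau_m^2]\,\omega_{\varepsilon\mathbf h_m}=-\frac\pi6\,d\Phi_{m-1}.$$

For $1\le r\le m-1$, define the linear operation
$$E_r\Psi=[\tau_r^2]\ \frac1{2\pi i}\oint_{|p_{r+1}-x_r|=\delta}(p_{r+1}-x_r)\,\Psi\,dp_{r+1}.$$
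The system $\mathbf h_r$ does not involve $p_{r+1}$. So in each summand of $\Phi_r$, the variable $p_{r+1}$ occurs only as the argument of the first factor. By (4.3), integrating that factor gives a multiple of $\tau_r^2$. The other factors may then be evaluated at $\tau_r=0$. Hence $E_r\Phi_r=\frac13\Phi_{r-1}$, and by induction
$$E_1\cdots E_{m-1}[\tau_m^2]\,\omega_{\varepsilon\mathbf h_m}=-\frac{\pi}{2\cdot3^m}\,d\Phi_0. \tag{4.4}$$

*Conclusion.* Write each $[\tau_i^2]$ as a Cauchy integral over $|\tau_i|=\delta^2/9$. The left side of (4.4) is then an integral of $\omega_{\varepsilon\mathbf h}$ over a compact family of $k$-rosettes $\mathbf h$, against a complex measure independent of $\varepsilon$ and $X$. By (4.1), its coefficient of $\varepsilon^k$ lies in the closed subspace $\theta(\mathcal L)$. So $d[\varepsilon^k]\Phi_0\in\theta(\mathcal L)$.

Since $p_1=x_0$, we have $\Phi_0=\sum_j\prod_{i=0}^m\lambda_j^2\varphi_\emptyset(\lambda_jx_i)$. Therefore
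$$[\varepsilon^k]\Phi_0=k\sum_{\substack{n_0+\dots+n_m=k\\ n_i\ge2}}\ell_{n_0}\cdots\ell_{n_m}\;x_0^{n_0-2}\cdots x_m^{n_m-2}.$$
Thus $d[\varepsilon^k]\Phi_0$ is a polynomial in $(x_0,\dots,x_m)$ whose values on a nonempty open set lie in $\theta(\mathcal L)$. All its coefficients then lie in $\theta(\mathcal L)$. This proves (4.2). ∎

## 5. Approximation by skinning maps

**Proposition 5.1.** *For every admissible $\mathbf h$, the map $\sigma_{\mathbf h}$ is a locally uniform limit of maps $\sigma_M$ with $M\in\mathcal M(S)$.*

The extra boundary surface $Z$ of $G(\mathbf h)$ is compressible. We will replace it by incompressible surfaces, using reflections in discs of small total area, and then cap those surfaces off.

**Lemma 5.2.** *Let $\Sigma$ be closed of genus at least two, let $Z_0\in\mathcal T(\Sigma)$, and let $\delta>0$. There is $W\in\mathcal M(\bar\Sigma)$ such that the image of $\sigma_W$ lies within Teichmüller distance $\delta$ of $Z_0$.*

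*Proof.* By (F2), we can choose $W$ with an arbitrarily deep collar and with totally geodesic boundary arbitrarily close to $\overline{Z_0}$. The image of $\sigma_W$ contains the mirror image of that boundary. Its diameter is small by (F3). ∎

The class $\mathcal M(\bar S)$ is also nonempty when $n>0$. Take a compact acylindrical manifold with boundary of genus $g+n/2\ge2$, and pare it along $n/2$ disjoint annuli with connected complement.

**Lemma 5.3.** *Let $N$ be the pared manifold of a torsion-free geometrically finite group whose component stabilizers are all quasi-Fuchsian. Let its boundary components be $S,\Sigma_1,\dots,\Sigma_r$. Assume that no loxodromic element stabilizes two distinct components lying over $S$, and that $N$ has no cusps if $S$ is closed. Let $W_i\in\mathcal M(\bar\Sigma_i)$, and form $M$ by gluing each $W_i$ to $N$ along $\Sigma_i$.*

*Then $M\in\mathcal M(S)$. For each $X\in\mathcal T(S)$ there are points $Z_i$ in the image of $\sigma_{W_i}$ such that $\sigma_M(X)$ is the $S$-coordinate of $\sigma_N(X,Z_1,\dots,Z_r)$.*

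*Proof.* Write $\sigma_N^i$ for the $\Sigma_i$-coordinate of $\sigma_N$. By (F4), the continuous self-map
$$(Z_i)_i\longmapsto\big(\sigma_{W_i}(\sigma_N^i(X,Z_1,\dots,Z_r))\big)_i$$
of $\prod\mathcal T(\Sigma_i)$ has relatively compact image. By Brouwer's theorem it has a fixed point.

At that point, the two marked quasi-Fuchsian groups associated to each $\Sigma_i$ agree. This is a solution of Thurston's gluing problem [Mo], [Mc1]. The combination theorems give a geometrically finite structure on $M$, pared along the union of the paring loci. Its group contains the group of $N$ at $(X,Z_1,\dots,Z_r)$, with the same component over $S$. This gives the formula for $\sigma_M(X)$. If $S$ is closed, none of the pieces has cusps, so $M$ has none.

The boundary group of $M$ is quasi-Fuchsian. So to prove acylindricity, it suffices to show that no loxodromic $\gamma$ stabilizes two components of the domain of discontinuity. Each component belongs to an $N$-vertex of the Bass–Serre tree of the gluing, and $\gamma$ would fix both vertices. They are distinct by hypothesis. Then $\gamma$ fixes the path between them, and so it fixes two edges at a $W_i$-vertex. This contradicts the acylindricity of $W_i$. ∎

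*Proof of Proposition 5.1.* Put $G=G(\mathbf h)$. The surface $Z=\Omega'/G$ has a projective structure, so round discs in $Z$ make sense. We count small horodisc neighbourhoods of the punctures as round discs. These lift to round discs in $\Omega'$ tangent to the limit set at parabolic points.

**Step 1: chains of discs.** Fill in the punctures of $Z$ and fix a simplicial triangulation with the punctures among its vertices. Take its edges to be piecewise circular. Arrange that near each vertex or corner they are straight rays in some projective chart, and that they are vertical rays at each puncture.

Put a small disc about each vertex and corner. Cut the remaining arcs into short pieces. On each piece, put the disc whose boundary crosses the arc orthogonally at the ends of the piece. This gives chains of tangent discs along the edges. Shrink these discs slightly, and bridge each resulting gap with a tiny disc orthogonal to its two neighbours.

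We obtain finitely many embedded closed discs in an arbitrarily small neighbourhood of the 1-skeleton. Any two are disjoint or orthogonal, and their intersection graph is a subdivision of the 1-skeleton. Each complementary region is a compact polygon. It is bounded by a cycle of at least six distinct discs, in which non-consecutive discs are disjoint.

Let $\mathscr D$ be the family of all lifts of these discs to $\Omega'$. The preimage of the 1-skeleton has area zero, and the sphere has finite area. Hence *the spherical area of $\bigcup\mathscr D$ can be made arbitrarily small*.

**Step 2: reflections.** Remove from $\mathbb H^3$ the open half-spaces over the discs of $\mathscr D$. What remains is a $G$-invariant, locally finite, right-angled polyhedron $\Pi$. By Poincaré's theorem it is a fundamental polyhedron for the group $R$ generated by reflections in its faces. So $G'=R\rtimes G$ is discrete.

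Suppose $\mathscr D$ has $c$ orbits under $G$. Define $G'\to(\mathbb Z/2)^c$ by killing $G$ and sending each generating reflection to the basis vector of its orbit. Let $G_1\supset G$ be the kernel. It preserves orientation. It is also torsion-free, because the stabilizer in $G'$ of a point of $\Pi$ is generated by at most two commuting reflections from different orbits.

The Kleinian manifold of $G_1$ is glued from $2^c$ copies of the Kleinian manifold of $G$ with the half-spaces removed. It is compact if $n=0$. In general it is compact outside finitely many standard rank-one cusps. Each of these is obtained by cutting a cusp of $G$ along the plane over its horodisc and doubling. Thus $G_1$ is geometrically finite. Its conformal boundary has two kinds of components.

* There are $2^c$ copies of $X_0$ or its mirror image, covered by the $G'$-translates of $U$. Their groups are conjugates of $\Gamma$. We identify $S$ with the copy $U/\Gamma$.
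* There are closed surfaces tiled by the polygons. The sides of a lifted polygon lie on a closed chain of circles, with consecutive circles orthogonal and the others disjoint. Reflections in these circles generate a convex cocompact quasi-Fuchsian reflection group, and the images of the polygon tile one of its two components. The corresponding stabilizer in $G_1$ has finite index in this group, so it is quasi-Fuchsian.

Every $G'$-translate of $U$ other than $U$ lies in a $\Gamma$-translate of a foot or in a disc of $\mathscr D$. Its closure therefore meets $\overline U$ in at most one point. Hence no loxodromic element stabilizes two translates of $U$. So the pared manifold $N$ of $G_1$ satisfies the hypotheses of Lemma 5.3.

**Step 3: caps.** Fix $W_*\in\mathcal M(\bar S)$ once and for all. By (F4), its skinning image lies within some distance $C_*$ of $X_0$. Glue $W_*$ or its mirror image to each boundary component of the first kind other than $S$, using the identification of that component with $X_0$ or its mirror image.

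Given $\delta>0$, glue to each component of the second kind a manifold from Lemma 5.2. Choose it so that its skinning image lies within $\delta$ of the conformal structure that $G_1$ induces on that component. By Lemma 5.3, the result $M$ lies in $\mathcal M(S)$. It does not depend on $X$.

**Step 4: convergence.** Let $X$ be represented by $\mu$. By Lemma 5.3, $\sigma_M(X)$ is the bottom conformal structure of $f\Gamma f^{-1}$, where $f$ has a $G_1$-invariant Beltrami coefficient $\mu_1$ with these properties:

* $\mu_1=\mu$ on $U$;
* $|\mu_1|\le\tanh C_*$ over the other components of the first kind;
* $|\mu_1|\le\tanh\delta$ over the components of the second kind.

Outside $\bigcup\mathscr D$, almost every point lies in $GU$ or in a lifted polygon. On $GU$ we have $\mu_1=\mu^G$, since $G\subset G_1$. On the polygons we have $\mu^G=0$ and $|\mu_1|\le\delta$.

Now let $\delta$ and the area of $\bigcup\mathscr D$ tend to zero. Then $\mu_1\to\mu^G$ in measure, with norms bounded away from $1$. Hence $f\to f_{\mathbf h}$, and $\sigma_M(X)\to\sigma_{\mathbf h}(X)$ for every $X$. Skinning maps are 1-Lipschitz for the Teichmüller metric, so the convergence is locally uniform. ∎

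## 6. Proofs of the theorems

*Proof of Theorem A.* Necessity was proved in §2. By Propositions 4.1, 4.2 and 5.1, $\nabla F\circ\beta$ is a blow-up whenever $F$ is a polynomial with a critical point at $\beta(X_0)$. The point $X_0$ was arbitrary. So this holds for every polynomial with a critical point in $\mathcal B$.

Now let $F$ be any polynomial, and let $C\subset\mathcal B$ be compact. Since $\mathcal B$ is open, there are a linear functional $\ell$ and a point $b\in\mathcal B$ with $\ell(b)=1>\max_C|\ell|$. The polynomials $F\cdot(1-\ell^j)^2$ have a critical point at $b$. They converge to $F$ uniformly on a neighbourhood of $C$, so their gradients converge on $C$. Since the set of blow-ups is closed, $\nabla F\circ\beta$ is a blow-up.

By (F1), the same then holds for every holomorphic function $F$ on $\mathcal B$. ∎

*Proof of Theorem B.* Use $\beta$ to identify $\mathcal T(S)$ with $\mathcal B$. Choose distinct points $b_i,b_i'\in O_i$.

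For $r=r_i$, the hypothesis says that $\dim Q-r\ge r(r-1)/2$. Take affine coordinates $x_1,\dots,x_r,y_1,\dots,y_{\dim Q-r}$ centred at $b_i'$. Give $r(r-1)/2$ of the $y$-coordinates the additional names $y_{ab}$, for $1\le a<b\le r$. By polynomial interpolation, there is a polynomial $F$ that has a nondegenerate critical point at each $b_i$, and whose 3-jet at each $b_i'$ is
$$\sum_ax_a^3+\sum_{a<b}y_{ab}\,x_ax_b+\sum_cy_c^2.$$
By Theorem A, choose $M_j$ and $t_j$ with $t_j^{-1}\kappa\circ\sigma_{M_j}\to\nabla F$. The derivatives converge as well.

Each $b_i$ is a nondegenerate zero of $\nabla F$. So for large $j$, the map $\kappa\circ\sigma_{M_j}$ has a nondegenerate zero in $O_i$. This proves (1).

Near $b_i'$, write the Hessian of $F$ in $(x,y)$-blocks as
$$\begin{pmatrix}A&C\\ C^{\mathsf T}&D\end{pmatrix}.$$
At $b_i'$ we have $A=0$, $C=0$ and $D=2I$. Consider the Schur complement $A-CD^{-1}C^{\mathsf T}$, which is just $A$ if there are no $y$-coordinates. It vanishes at $b_i'$. Its linear part has diagonal entries $6x_a$ and off-diagonal entries $y_{ab}$. It is therefore a submersion at $b_i'$ to the space of symmetric $r\times r$ matrices.

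By Lemma 2.2 and (2.2), the forms $t_j^{-1}b^{M_j}$ are holomorphic and symmetric, and they converge to the Hessian of $F$. So for large $j$, their Schur complements also vanish at a point of $O_i$ where the lower right block is invertible. There $b^{M_j}$ has a kernel of dimension exactly $r_i$. By Lemma 2.2, so does $d\sigma_{M_j}$. This proves (2). ∎

**Remark.** The opposite behaviour also occurs on compact sets. If $F$ is a nondegenerate quadratic form, then $\nabla F\circ\beta$ is an embedding. So for every compact subset of $\mathcal T(S)$, Theorem A gives a manifold $M\in\mathcal M(S)$ whose skinning map is injective and has no critical points on that set.
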